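# Flattenings are nearly optimal natural proofs for tensor rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minors of a flattening certify rank $n^{\lfloor d/2\rfloor}$ for tensors in $(\mathbb C^n)^{\otimes d}$, while a generic tensor has rank about $n^{d-1}/d$. Assuming that low-noise learning parity with noise (LPN) is hard, we prove that no nonzero, efficiently computable integer polynomial of polynomial degree vanishes on all tensors of rank $n^{d/2+\varepsilon}$. This determines the exponent that algebraically natural proofs can reach, for every even $d$. Adding a MinRank assumption gives the optimal exponent for every order and format, including $n^{1+\varepsilon}$ for $n\times n\times n$. The same thresholds hold for a broad class of algebraic algorithms for generic tensor decomposition.

## 1. The problem and the results

Consider tensors of format $n_1\times\dots\times n_d$, with $M=n_1\cdots n_d$ entries. An **equation for rank $r$** is a nonzero polynomial $f$ in these entries such that

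$$f\Big(\sum_{i=1}^r a_i^1\otimes\dots\otimes a_i^d\Big)=0$$

identically. Then $f(T)\ne0$ certifies that $T$ has rank, and border rank, greater than $r$. Minors of flattenings give equations for every rank below

$$\Phi(n_1,\dots,n_d)=\max_{S\subseteq[d]}\ \min\Big(\prod_{j\in S}n_j,\ \prod_{j\notin S}n_j\Big)\le\sqrt M .$$

We use two notions of efficiency for a family of polynomials of degree $M^{O(1)}$.

- It is **integer-natural** if it has integer coefficients, and its values on $\ell$-bit integer inputs are computed by Boolean circuits of size $(M\ell)^{O(1)}$. This class is closed under polynomial-size determinants and, by interpolation, under taking coefficients in one variable.
- It is **VP-natural** if it has arithmetic circuits of size $M^{O(1)}$ with arbitrary complex constants. Such equations are the algebraically natural proofs of Forbes–Shpilka–Volk [FSV] and Grochow–Kumar–Saks–Saraf [GKSS].

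How far beyond $\Phi$ can natural equations go? This is the tensor-rank case of a problem left open in [FSV, GKSS]: to base an algebraic natural-proofs barrier on a standard hardness assumption.

### Previous results

**Barriers for particular methods.** Efremenko, Garg, Oliveira and Wigderson [EGOW] proved that linear rank methods cannot exceed $2^dn^{\lfloor d/2\rfloor}$. For $d=3$ this was improved to $6n-4$ [GMOW], and then to $2n-1$ by Lovitz [L]. Kothari, Moitra and Wein [KMW] gave an $O(n)$ barrier for constant-degree flattenings that are rank-additive. They explicitly left open non-additive flattenings and other approaches. These barriers are unconditional, but nonlinear equations can escape the linear ones [DM].

**Barriers for all natural equations.** Kumar, Ramya, Saptharishi and Tengse [KRST] proved a conditional barrier for VNP. I know of no earlier one for tensor rank. Degree alone is no obstacle: for $d=3$, equations of polynomial degree exist up to rank $\Omega(n^2)$ [KV].

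**Decomposition.** Polynomial-time algorithms handle generic components up to rank $(2-\varepsilon)n$ for $d=3$ [KMW], and $\Omega(n^2)$ for $d=4$ [JLV]. For random components, Wein [W] proved that low-degree polynomial estimators fail beyond $n^{d/2}$, up to logarithmic factors. The algorithms known beyond that threshold take superpolynomial time [JMX].

### Hypotheses

An *$\eta$-random set* contains each element independently with probability $\eta$. For a finite field $F$, the distribution $\mathrm{LPN}_F(N,K,\eta)$ is that of $(G,Gs+e)$. Here $G\in F^{N\times K}$ and $s\in F^K$ are uniform, and $e$ is uniform on an $\eta$-random set $\Omega\subseteq[N]$ and zero elsewhere.

Each hypothesis says that, for all constants $0<\delta<1$ and $c\ge1$, no circuits of size $K^{O(1)}$ perform the stated task for infinitely many $K$.

- **(H1) Binary LPN.** Distinguish $\mathrm{LPN}_{\mathbb F_2}(\lceil K^c\rceil,K,K^{\delta-1})$ from uniform with advantage $1/4$.
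- **(H1′) Search LPN over prime fields.** For some primes $p=p_K\le2^{K^c}$, recover $s$ from $\mathrm{LPN}_{\mathbb F_p}(\lceil K^c\rceil,K,K^{\delta-1})$ with probability $1/2$.
- **(H2) MinRank.** For some $a,b\le K^c$ and $K^\delta\max(1,a/K,b/K)\le\rho<\min(a,b)$, distinguish $(G,Gs+AB^{\top})$ from uniform with advantage $1/4$. Here the $K$ columns of $G$ are $a\times b$ matrices, $A$ and $B$ have $\rho$ columns, and $G,s,A,B$ are uniform over $\mathbb F_2$.

(H1) and (H1′) are standard low-noise LPN assumptions; see [A, JLS]. (H2) is less standard, since it covers more overdetermined instances than MinRank signature schemes use. Its range stays a polynomial factor away from the range where the linearization attacks of [B+] run in polynomial time.

### What is new

**Theorem 1.** Fix $d\ge3$ and $\varepsilon>0$, and take any sequence of formats of order $d$ with $M\to\infty$.

- **(a)** Under (H1), there are no integer-natural equations for rank $r\ge M^{1/2+\varepsilon}$.
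- **(b)** Under (H1′) and the generalized Riemann hypothesis (GRH), there are no VP-natural equations for rank $r\ge M^{1/2+\varepsilon}$.
- **(c)** Under (H1) and (H2), there are no integer-natural equations for rank $r\ge\Phi\cdot M^{\varepsilon}$.

For format $n\times\dots\times n$ with $d$ even, $\Phi=\sqrt M$, so the exponent in (a) and (b) is optimal. The exponent in (c) is always optimal. GRH is used only to remove complex constants.

The same exponents hold for the Waring rank of degree-$d$ forms in $n$ variables. Indeed, the multiplication map from tensors onto forms is linear and surjective, and it sends rank one to Waring rank at most $2^{d-1}$. So equations for Waring rank pull back to equations for tensor rank.

**Theorem 2.** Fix $d\ge3$ and $\varepsilon>0$, and consider format $n\times\dots\times n$. Assume either (H1) and $r\ge n^{d/2+\varepsilon}$, or (H1), (H2) and $r\ge n^{\lfloor d/2\rfloor+\varepsilon}$.

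- **(a)** For large $n$, a polynomial-size matrix with integer-natural entries has the same rank at a generic sum of $r$ rank-one tensors as at a generic tensor. Thus no such flattening detects rank $r$, additively or otherwise.
- **(b)** No constant-depth algebraic recovery scheme (Section 5) finds even one component of a generic sum of $r$ rank-one tensors.

### The idea

Davies and Eldar [DE] showed that, in joint sparse recovery, the rank of the data matrix can be traded against sparsity. Their rank-aware pursuit lowers the rank of a residual step by step while keeping its sparsity matched to it.

Our reduction makes a loosely similar trade, in the direction of hardness. Regard a flattening of rank $K$ as a matrix $UC$ of multiple measurements, with dictionary $U$. If sparse recovery is hard, then we can halve $K$ while keeping a given natural polynomial nonzero, at the price of a sparse remainder. The remainder's number of terms scales as $\sqrt K$, and the rank of each term scales as $1/\sqrt K$. So every halving costs about $\sqrt M$ in tensor rank.

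Low-rank-plus-sparse recursions under LPN also underlie trapdoored matrices [BN, VZ]. To obtain the factor $1/\sqrt K$ we add the classical degeneration of determinantal varieties to unions of lattice paths [S, HT]. We prove the form of it that we need.

## 2. Tests and two lemmas

Let $F$ be a field. Let $g(G,y)$ be a nonzero polynomial over $F$ in an $N\times K$ matrix $G$ and a vector $y$ of length $N$.

Call $\Omega\subseteq[N]$ **silent** if $g(G,Gs+e)$ is the zero polynomial in $G$, $s$ and $(e_i)_{i\in\Omega}$, where $e_i=0$ for $i\notin\Omega$. Subsets of silent sets are silent, and $[N]$ is not silent.

- $g$ is an **$(N,K,\eta)$-sparsity test** if an $\eta$-random set is silent with probability at least $1/2$. It is then also a test for every smaller $\eta$.
- $g$ is an **$(a,b,K,\rho)$-rank test** if $N=ab$ and $g(G,Gs+AB^\top)$ is identically zero, where $A$ is $a\times\rho$ and $B$ is $b\times\rho$. This forces $\rho<\min(a,b)$.

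A **pullback** of a polynomial $f$ is its composition with an affine-linear map over $F$. A pullback of a pullback is a pullback.

The first lemma is a hybrid argument that passes from one measurement vector to many.

**Lemma 3.** Let $\mathcal N\subseteq F^N$. Suppose that no nonzero pullback $g(G,y)$ of $f$ vanishes at all points $(G,Gs+e)$ with $G\in F^{N\times K}$, $s\in F^K$ and $e\in\mathcal N$. Let $h$ be a pullback of $f$ with $h(y_1,\dots,y_m)\ne0$ for some $y_j\in F^N$. Then there are $G$, $s_j$ and $e_j\in\mathcal N$ with

$$h(Gs_1+e_1,\dots,Gs_m+e_m)\ne0 .$$

*Proof.* Suppose the first $j-1$ arguments have been replaced, using a matrix $G_0$, and the value of $h$ is nonzero. For $j=1$, take any $G_0$. Treat the chosen $s_i,e_i$ and the remaining $y_i$ as constants, and put

$$g(G,y)=h(Gs_1+e_1,\dots,Gs_{j-1}+e_{j-1},\,y,\,y_{j+1},\dots,y_m).$$

This substitution is affine in $(G,y)$, so $g$ is a pullback of $f$. Also $g(G_0,y_j)\ne0$. By hypothesis, $g(G,Gs_j+e_j)\ne0$ for some $G$, $s_j$ and $e_j\in\mathcal N$. Continue with this $G$. ∎

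The second lemma turns a test for rank $\rho$ into a test for about $\rho^2/16$ random errors.

**Lemma 4.** Let $g$ be an $(a,b,K,\rho)$-rank test of degree at most $\Delta$, and let $|F|>ab\Delta$. Suppose $0<\eta\le1$ and $\rho\ge\lfloor4\sqrt{ab\eta}\rfloor$. Then some linear combination of at most $ab\Delta+1$ pullbacks of $g$ is an $(ab,K,\eta)$-sparsity test.

*Proof.* Let $D_t$ be the diagonal operator that multiplies entry $(i,j)$ of an $a\times b$ matrix by $t^{ij}$. Write

$$g(D_tG,D_ty)=t^{k}\big(g_*(G,y)+O(t)\big),\qquad g_*\ne0 .$$

The left side has degree at most $ab\Delta$ in $t$. By interpolation, $g_*$ is a linear combination of $ab\Delta+1$ pullbacks of $g$. We show that $g_*$ is the required test.

*Step 1: one path.* A monotone lattice path is a set

$$P=\{(i,j):c_{i-1}\le j\le c_i\},\qquad 1=c_0\le c_1\le\dots\le c_a=b .$$

Put $\alpha_1=0$, $\alpha_{i+1}=\alpha_i+c_i$ and $\beta_j=\max_i(ij-\alpha_i)$. For fixed $j$, the successive differences of $ij-\alpha_i$ are $j-c_i$, which do not increase with $i$. So $i$ attains the maximum exactly when $c_{i-1}\le j\le c_i$. Hence

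$$\alpha_i+\beta_j\ge ij,\quad\text{with equality exactly on }P .$$

Let $e$ be a matrix over the algebraic closure $\bar F$ whose support is exactly $P$. Each step along $P$ enters a new row or a new column. We can therefore choose nonzero $u_i,v_j$ successively so that $u_iv_j=e_{ij}$ on $P$. The rank-one matrix $(u_it^{\alpha_i}\cdot v_jt^{\beta_j})_{ij}$ then equals $D_t(e+te')$ for some matrix $e'$ over $\bar F[t]$.

*Step 2: a union of $\rho$ paths is silent.* Let $e$ be a sum of $\rho$ matrices as in Step 1. Then $D_t(e+te')$ is a sum of $\rho$ rank-one matrices, for some polynomial $e'$. Since $g$ is a rank test,

$$g\big(D_tG,\ D_t(Gs+e+te')\big)=0 .$$

Divide by $t^k$ and set $t=0$ to get $g_*(G,Gs+e)=0$. Each of the $\rho$ summands ranges over a Zariski-dense set of matrices supported on its path. So the identity holds for every $e$ supported on the union of the paths.

*Step 3: random sets are covered.* Order $[a]\times[b]$ coordinatewise. Every chain lies in a monotone path. By Dilworth's theorem, a set with no antichain of size $\rho+1$ is covered by $\rho$ paths, and so is silent. An antichain is determined by its set of rows and its set of columns. Thus an $\eta$-random set contains an antichain of size $\rho+1$ with probability at most

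$$\binom a{\rho+1}\binom b{\rho+1}\eta^{\rho+1}\le\Big(\frac{\exp(2)\,ab\eta}{(\rho+1)^2}\Big)^{\rho+1}\le\frac{\exp(2)}{16}<\frac12 .\qquad∎$$

## 3. The reduction

The following theorem is unconditional.

**Theorem 5.** Let $f$ be an equation for rank $r$ over $F$, in a format of order $d\ge2$ with $M$ entries. Suppose $\deg f\le\Delta$ and $|F|>2M\Delta$. Let $\lambda\ge1$ be an integer, and put $\Gamma=256\lambda^2\log_2(2M)$.

- **(i)** If $r\ge\Gamma^{d-2}\sqrt M$, then for some $\lambda\le K\le N\le M$, a linear combination of at most $M\Delta+1$ pullbacks of $f$ is an $(N,K,\lambda/K)$-sparsity test.
- **(ii)** If $r\ge\Gamma^{d-2}\Phi$, then either the conclusion of (i) holds, or some pullback of $f$ is an $(a,b,K,\rho)$-rank test with $\lambda\le K\le ab\le M$ and $\rho=\lceil\lambda\max(1,a/K,b/K)\rceil$.

*Proof.* We treat both cases together. Suppose the conclusion fails. We will find a tensor of rank at most $r$ at which $f$ is nonzero, which is a contradiction. Below, "pullback" means a pullback of $f$. Since $|F|>\Delta$, every nonzero pullback takes a nonzero value over $F$.

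**A potential.** Define a function $\Psi$ of formats, and a function $\psi$, as follows:

- In case (i), $\Psi(m_1,\dots,m_j)=\sqrt{m_1\cdots m_j}$ and $\psi(a,b,K)=\sqrt{ab/K}$.
- In case (ii), $\Psi=\Phi$ and $\psi(a,b,K)=\min\big(a,b,\max(1,a/K,b/K)\big)$.

For $1\le K\le ab$ we have

$$\psi(a,b,K)\,\Psi(K,m_3,\dots,m_j)\le\Psi(a,b,m_3,\dots,m_j).\tag{1}$$

In case (i) this is an equality. In case (ii), assume $a\le b$ and write $\Phi(K,m_3,\dots,m_j)=\min(KP,Q)$, where $P$ and $Q$ are the products over the two parts of a partition of $m_3,\dots,m_j$. If $K\ge b$, then $\psi=1$ and the left side of (1) is at most $\min(abP,Q)$. If $K<b$, then $\psi=\min(a,b/K)$ and the left side is at most $\min(bP,aQ)$. Both bounds are at most $\Phi(a,b,m_3,\dots,m_j)$.

**Two replacement rules.** Let $1\le K\le ab\le M$, and let $m$ be arbitrary.

- **(S)** Every nonzero pullback on $(F^K)^m$ is nonzero at some tuple $(\ell_i+e_i)_i$, where the $\ell_i$ span a space of dimension at most $K/4$, and each $e_i$ has at most $16\lambda$ nonzero entries.
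- **(R)** Every nonzero pullback on $(F^{a\times b})^m$ is nonzero at some tuple $(L_i+E_i)_i$, where the $L_i$ span a space of dimension at most $K/4$, and each $E_i$ has rank at most $16\lambda\,\psi(a,b,K)$.

If $K<4\lambda$, take $\ell_i=0$ and $L_i=0$. This works because then $K\le16\lambda$ and $\min(a,b)\le16\lambda\psi$. Otherwise put $k=\lfloor K/4\rfloor$, so that $k\ge\lambda$ and $k\ge K/8$. We apply Lemma 3 with matrices $G$ of $k$ columns.

For (S), let $\mathcal N$ consist of the vectors in $F^K$ with at most $16\lambda$ nonzero entries. Suppose a nonzero pullback $g$ violates the hypothesis of Lemma 3. The polynomial $g(G,Gs+e)$ has degree at most $2\Delta<|F|$, so every set of size at most $16\lambda$ is silent. A $(\lambda/k)$-random subset of $[K]$ has mean size at most $8\lambda$. By Markov's inequality, $g$ is a $(K,k,\lambda/k)$-sparsity test, which we have excluded.

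For (R), let $\mathcal N$ consist of the matrices of rank at most $\rho$, where

$$\rho=\big\lfloor4\sqrt{ab\lambda/k}\big\rfloor\ \text{ in case (i)},\qquad \rho=\big\lceil\lambda\max(1,a/k,b/k)\big\rceil\ \text{ in case (ii)}.$$

Since $k\ge K/8$, in both cases $\min(a,b,\rho)\le16\lambda\psi(a,b,K)$. By the same degree bound, a pullback violating the hypothesis of Lemma 3 is an $(a,b,k,\rho)$-rank test. In case (ii) this is excluded directly. In case (i), Lemma 4 turns it into an excluded $(ab,k,\lambda/k)$-sparsity test. This proves (S) and (R).

**Claim.** Take any format of order $j\ge2$ with at most $M$ entries. Every nonzero pullback $h$ on that tensor space is nonzero at some tensor of rank at most $\Gamma^{j-2}\Psi$, where $\Psi$ is evaluated at that format.

We use induction on $j$. For $j=2$, every matrix has rank at most $\min(m_1,m_2)\le\Psi(m_1,m_2)$.

Let $j\ge3$, and let the format be $(a,b,m_3,\dots,m_j)$. The *flattening rank* of a tensor will mean its rank as a matrix with $ab$ rows. We maintain tensors $R,X$ and an integer $K$ such that

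$$h(R+X)\ne0\quad\text{and}\quad X\text{ has flattening rank at most }K .$$

Initially $R=0$, $K=ab$, and $X$ is any tensor with $h(X)\neq0$.

While $K\ge1$, factor $X=UC$. Here $U$ has $K$ columns, each an $a\times b$ matrix, and $C$ is a tensor of format $(K,m_3,\dots,m_j)$. Make the following three changes in turn. Each varies one group of variables on which $R+UC$ depends affinely. So each concerns a nonzero pullback, and each preserves $h(R+UC)\ne0$.

1. Fix $U$ and vary $C$. By induction we may take
$$C=\sum_{i=1}^q u_i\otimes w_i,\qquad q\le\Gamma^{j-3}\,\Psi(K,m_3,\dots,m_j),$$
with $u_i\in F^K$ and each $w_i$ a rank-one tensor in the last $j-2$ modes.

2. Fix $U$ and the $w_i$, and vary the $u_i$. By (S) we may take $u_i=\ell_i+e_i$.

3. Fix $C$ and vary the columns of $U$. By (R) we may take $U=L+E$, where $\operatorname{rank}L\le K/4$, and each column of $E$ is an $a\times b$ matrix of rank at most $16\lambda\psi(a,b,K)$.

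Now

$$UC=\underbrace{LC+\sum_i(E\ell_i)\otimes w_i}_{X'}\ +\ \underbrace{\sum_i(Ee_i)\otimes w_i}_{R'} .$$

The flattening rank of $X'$ is at most $K/4+K/4$. Each $Ee_i$ is a combination of at most $16\lambda$ columns of $E$. So, by (1), the tensor rank of $R'$ is at most

$$q\cdot256\lambda^2\,\psi(a,b,K)\le256\lambda^2\,\Gamma^{j-3}\,\Psi(a,b,m_3,\dots,m_j).$$

Replace $(R,X,K)$ by $(R+R',X',\lfloor K/2\rfloor)$. After at most $\log_2(2M)$ rounds, $K=0$ and $X=0$. Then $h(R)\ne0$, and $R$ has tensor rank at most $\Gamma^{j-2}\Psi$. This proves the claim.

Applying the claim to $h=f$ gives the contradiction. ∎

## 4. Proof of Theorem 1

Suppose the equations exist, with degree at most $\Delta=M^{O(1)}$. Choose $0<\delta<1$ with $2\delta(d-2)<\varepsilon$, and put $\lambda=\lceil M^\delta\rceil$. For large $M$ we have $\Gamma^{d-2}\le M^\varepsilon$, so the rank condition of Theorem 5 holds.

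The tests it produces have $M^\delta\le K\le M$. Hence $K\to\infty$, and anything polynomial in $M$ is polynomial in $K$. We may pass to a subsequence on which the values of $K$ are distinct.

### Parts (a) and (c)

**Passing to characteristic two.** Let $f$ be integer-natural, and let $2^v$ be the largest power of two dividing all its coefficients. At some point of $\{0,\dots,\Delta\}^M$, the value of $f$ is nonzero and has $M^{O(1)}$ bits. So $v\le M^{O(1)}$. The polynomial $\bar f=(f/2^v)\bmod2$ is nonzero and satisfies the same identity as $f$. It is therefore an equation for rank $r$ in characteristic two.

Let $F=\mathbb F_{2^\nu}$, where $\nu=\lceil\log_2(8M\Delta)\rceil$. Polynomial-size Boolean circuits evaluate $\bar f$ over $F$ as follows. Lift the inputs to $0/1$ polynomials in $\mathbb Z[x]$ of degree less than $\nu$. Compute $f$ on these lifts by evaluating at $x=0,\dots,\nu\Delta$ and interpolating. Divide by $2^v$, and reduce modulo 2 and the defining polynomial of $F$.

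Apply Theorem 5 to $\bar f$. The resulting test $g$ has degree at most $\Delta$ and polynomial-size Boolean circuits. By the Schwartz–Zippel lemma, it vanishes at a uniform input with probability at most $1/8$. Fix a basis $\omega_1,\dots,\omega_\nu$ of $F$ over $\mathbb F_2$.

**A sparsity test contradicts (H1).** Take $\nu N$ binary samples with noise parameter $\eta=K^{\delta/2-1}$. Split them into $\nu$ blocks $(G^{(i)},y^{(i)})$, and form

$$(G,y)=\sum_i\omega_i\,(G^{(i)},y^{(i)}).$$

Uniform samples give a uniform pair over $F$. LPN samples give $y=Gs+e$, with $e$ supported in an $\eta'$-random set. Here $\eta'\le\nu\eta\le\lambda/K$ for large $M$. So on LPN samples, $g(G,y)=0$ with probability at least $1/2$. Testing whether $g(G,y)=0$ thus has advantage at least $3/8$. This proves (a).

**A rank test contradicts (H2).** Let $g$ be an $(a,b,K,\rho)$-rank test as in Theorem 5(ii). Take a binary MinRank instance with $a\times\nu b$ matrices and rank parameter $\rho$. For large $M$,

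$$K^{\delta/2}\max(1,a/K,\nu b/K)\le\rho<\min(a,\nu b),$$

so (H2) applies to it. Cut each matrix into $\nu$ blocks of size $a\times b$, and combine the blocks with coefficients $\omega_i$. Uniform instances become uniform over $F$. Planted noise $AB^\top$ becomes $A(\sum_i\omega_iB_i)^\top$, where the $B_i$ are the blocks of $B$. So $g$ vanishes on every planted instance, and the advantage is at least $7/8$. Together with the previous paragraph, this proves (c).

### Part (b)

We first turn a sparsity test into a decoder. It is a version of the MUSIC support test in [DE], with $g$ in place of a rank computation. A coordinate is certified to lie outside the noise support when perturbing it makes the test nonzero.

**Lemma 6.** Let $g$ be an $(N,K,\eta)$-sparsity test of degree at most $\Delta$ over a finite field with $|F|\ge300KN\Delta$. With polynomially many field operations and evaluations of $g$, one can recover $s$ from $\mathrm{LPN}_F(8KN,K,\eta)$ with probability at least $3/4$.

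*Proof.* Split the samples into $8K$ batches of size $N$. In a batch $(G,y)$ with noise set $\Omega$, put $y^{(0)}=y+Gs'$ with $s'$ uniform. Obtain $y^{(i)}$ from $y^{(i-1)}$ by adding a uniform field element to coordinate $i$.

Condition on all the noise sets. If $\Omega\cup[i]$ is silent, then $g(G,y^{(i)})=0$. Otherwise this value is zero with probability at most $2\Delta/|F|$. There are at most $16KN$ evaluations, so all of them report silence correctly except with probability $0.11$.

Suppose they do. In a batch where $\Omega$ is silent, let $i$ be the first index for which $\Omega\cup[i]$ is not silent. Then $i\notin\Omega$, so row $i$ is a noise-free equation for $s$.

By Hoeffding's inequality, at least $K$ batches have silent noise sets, except with probability $\exp(-9K/4)<0.11$. The indices just defined depend only on the noise sets, so the corresponding rows are independent and uniform. The first $K$ of them are linearly dependent with probability at most $K/|F|<0.01$. Otherwise they determine $s$. ∎

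We also use a theorem of Bürgisser [Bü, Theorem 4.4]. Consider a system of integer polynomial equations in $m$ unknowns that has a complex solution. Suppose each polynomial has degree at most $D$, where $D\ge m$, and the absolute values of its coefficients sum to at most $w$. Under GRH, the system is solvable modulo at least

$$\pi(x)/D^{O(m)}-\sqrt x\,\log(wx)$$

primes $p\le x$.

Let $f$ be a VP-natural equation for rank $r$. Necessarily $r<M$. Replace the constants in its circuit by unknowns, and impose these conditions:

- Every coefficient of $f$ composed with the rank-$r$ parametrization is zero.
- Every coefficient of $f$ in degree above $\Delta$ is zero.
- One chosen nonzero coefficient of $f$, multiplied by an extra unknown, equals 1.

This system has a complex solution. The circuits involved have polynomial size, so $m\le M^{O(1)}$, and both $D$ and $\log w$ are at most $2^{M^{O(1)}}$. Hence the system is solvable modulo some prime $p$ with $300M^2\Delta<p\le2^{M^{O(1)}}$.

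We obtain an equation for rank $r$ over $\mathbb F_p$, of degree at most $\Delta$ and polynomial circuit size. Theorem 5(i) and Lemma 6 then give polynomial-size circuits that recover the LPN secret at noise rate $K^{\delta-1}\le\lambda/K$. This contradicts (H1′), and completes the proof of Theorem 1. ∎

## 5. Generic decomposition: proof of Theorem 2

Let $\mathbf T=\sum_{i=1}^ra_i^1\otimes\dots\otimes a_i^d$, where all coordinates of the vectors are independent indeterminates over $\mathbb Q$. Let $\mathbb K$ be the algebraic closure of the field they generate.

**Part (a).** Suppose the rank of the matrix at $\mathbf T$ is below its generic rank. Then any nonzero minor of maximal order is an integer-natural equation for rank $r$. This contradicts Theorem 1.

**The model for part (b).** A **recovery scheme of depth $k$** consists of integer-natural polynomials $P_j(T,z_1,\dots,z_j)$ and elements $\theta_j\in\mathbb K$, for $1\le j\le k$, such that:

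- $P_j(\mathbf T,\theta_1,\dots,\theta_{j-1},z)$ is a nonzero polynomial in $z$ with root $\theta_j$;
- $\theta_k$ is the ratio of the first coordinate of $a_1^1$ to the second.

This describes the generic behaviour of an algorithm that performs boundedly many rounds of polynomial-size linear algebra, and reads one component off boundedly many eigenvalues. Kernels, inverses and intersections contribute ratios of minors. Eigenvalues contribute the roots $\theta_j$, and a final division is a root of a linear polynomial. Simultaneous diagonalization and the algorithms of [JLV, KMW] have this form once their random choices are fixed.

**Part (b).** We show that a constant-depth scheme yields an integer-natural equation for rank $r-1$. First we reduce the depth to one, using a perturbed resultant in the spirit of Canny [C].

Suppose $k\ge2$. Write $x=(T,z_1,\dots,z_{k-2})$, and let $\xi=(\mathbf T,\theta_1,\dots,\theta_{k-2})$. Delete from $P_{k-1}$ the leading terms in $z_{k-1}$ whose coefficients vanish at $\xi$. Form the Sylvester resultant

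$$H(x,z_k,u)=\operatorname{Res}_{z_{k-1}}(P_{k-1},\,P_k+u).$$

Up to a nonzero factor in $\mathbb K$,

$$H(\xi,z_k,u)=\prod_\theta\big(P_k(\xi,\theta,z_k)+u\big),$$

where $\theta$ runs over the roots of $P_{k-1}(\xi,\cdot)$ with multiplicity.

Let $\mu$ be the number of these roots for which $P_k(\xi,\theta,\cdot)$ is identically zero. At $x=\xi$, the coefficient of $u^\mu$ is the product of the remaining polynomials $P_k(\xi,\theta,z_k)$. This product is nonzero. It includes the factor with $\theta=\theta_{k-1}$, so it vanishes at $\theta_k$.

The coefficient of $u^\mu$ in $H$ can therefore replace the pair $P_{k-1},P_k$. It is integer-natural, being obtained by a determinant and coefficient extractions. Each such step has polynomial overhead, and there are constantly many steps.

We are left with a nonzero integer-natural $Q(T,z)$ satisfying $Q(\mathbf T,\theta_k)=0$. Choose an integer $0\le z_0\le\deg Q$ with $Q(\cdot,z_0)\ne0$. Specialize the first summand of $\mathbf T$ to

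$$T_0=(z_0,1,0,\dots,0)\otimes(1,0,\dots,0)^{\otimes(d-1)} .$$

Then $f(T)=Q(T+T_0,z_0)$ is nonzero and vanishes on every sum of $r-1$ rank-one tensors. This contradicts Theorem 1, applied with a smaller $\varepsilon$. ∎

## 6. What is not proved

For odd $d$, LPN alone leaves a factor $\sqrt n$ between flattenings and the barrier. I close that gap only with (H2). Theorem 2 does not cover algorithms of superpolynomial algebraic degree or non-algebraic algorithms. Finally, the barrier concerns tensor and Waring rank, and does not settle the natural-proofs question for VP itself.
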